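\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\M}{\mathcal{M}_g}
\newcommand{\Mb}{\overline{\mathcal{M}}_g}
\newcommand{\T}{\mathcal{T}_g}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}
\title{Large genus asymptotics of Weil--Petersson measures on hypersurfaces in moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $D$ be an arbitrary algebraic hypersurface in the moduli space of curves of genus $g$. We show that, as $g\to\infty$, a Weil--Petersson random point of $D$ has the same Poisson length spectrum, and the same spectral gap $1/4-o(1)$, as a random point of the whole moduli space. The convergence is uniform in $D$, with no condition on its degree or singularities. The proof combines large genus volume asymptotics, a polynomial bound for plurisubharmonic potentials, and integral identities for the complex Hessians of length functions.
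\end{abstract}

\section{Introduction and statement of results}

This paper concerns the hyperbolic geometry of curves of large genus that satisfy one algebraic condition. Let $\omega$ be the Weil--Petersson form on $\M$, and let $\PP_g$ be the probability measure proportional to $\omega^{3g-3}$. A hypersurface $D\subset\M$, that is, a nonempty closed algebraic subvariety of pure codimension one, carries its own probability measure
$$\PP_D(E)=\int_{D\cap E}\omega^{3g-4}\Big/\int_{D}\omega^{3g-4}.$$

The asymptotics of Weil--Petersson volumes \cite{M2,MZ} have led to a precise description of a $\PP_g$-random surface. That description rests on integration in Fenchel--Nielsen coordinates, which is not available on $D$. The measure $\PP_D$ is singular with respect to $\PP_g$, and $D$ may be chosen to pass through any finite set of surfaces. Our main result is that the description nevertheless holds on every hypersurface.

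\begin{theo}\label{main}
For each $g$ let $D_g\subset\M$ be any hypersurface, and let $X$ have law $\PP_{D_g}$. Then, as $g\to\infty$:
\begin{enumerate}[(i)]
\item For disjoint bounded intervals $I_1,\dots,I_k\subset[0,\infty)$, the numbers of primitive closed geodesics on $X$ with lengths in $I_j$ converge jointly in law to independent Poisson variables with means
$$\int_{I_j}\frac{\cosh t-1}{t}\,dt.$$
\item With probability tending to one, $X$ contains no pair of pants or one-holed torus with geodesic boundary of length at most $c_0\log g$. Here $c_0>0$ is an absolute constant.
\item For every $\e>0$, the Cheeger constant of $X$ exceeds $\frac{\log2}{\pi+\log 2}-\e$ with probability tending to one.
\item The first positive Laplace eigenvalue $\lambda_1(X)$ tends to $1/4$ in probability.
\end{enumerate}
\end{theo}

\begin{rema}
{\rm Since the sequence $D_g$ is arbitrary, the convergence is uniform over all hypersurfaces. Examples are the curves with a vanishing thetanull, the Brill--Noether divisors, and the divisorial components of the Petri locus. Pushing forward gives the same result for hypersurfaces in any finite unramified cover of $\M$.}
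\end{rema}

Write $\sys X$ for the systole. The event $\sys X>L$ has positive limiting probability, so we obtain

\begin{coro}
Given $L$ and $\e>0$, there is $g_0$ such that for $g\ge g_0$ the set
$$\{X\in\M:\ \sys X>L,\ \lambda_1(X)>1/4-\e\}$$
meets every hypersurface of $\M$.
\end{coro}

One ingredient of the proof is a comparison valid for all events. For $E\subset\M$, let $E^+$ be the set of surfaces that are $(1+1/g)$-bi-Lipschitz to a surface in $E$.

\begin{theo}\label{dom}
There is an absolute constant $C$ such that for all large $g$, all hypersurfaces $D\subset\M$, and all Borel sets $E\subset\{\sys\ge1/g\}$,
$$\PP_D(E)\le g^{C}\,\PP_g(E^+).$$
\end{theo}

Both theorems come from a statement about positive currents. Put $N=3g-3$ and $dd^c=2i\partial\bar\partial$. A \emph{potential} is a continuous function $\phi:\M\to[-\infty,0]$ that takes the value $0$, is smooth where it is finite, and is $\omega$-plurisubharmonic, so that $\omega+dd^c\phi\ge0$. It defines a positive measure on $\M$,
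$$\nu_\phi=\frac{(\omega+dd^c\phi)\wedge\omega^{N-1}}{\int_{\M}\omega^N}=\Big(1+\frac{\Delta\phi}{N}\Big)\PP_g .$$
We call $\phi$ \emph{proper} if the sets $\{\phi\ge-M\}$ are compact.

\begin{theo}\label{pot}
For any sequence of proper potentials $\phi_g$, the mass of $\nu_{\phi_g}$ tends to $1$, and statements (i)--(iv) of Theorem \ref{main} hold for $\nu_{\phi_g}$.
\end{theo}

\bigskip\noindent
{\bf Notes and remarks.}
\begin{itemize}
\item For $\PP_g$ itself, (i) is due to Mirzakhani and Petri \cite{MP}, (ii) to Monk and Thomas \cite{MT}, (iii) to Mirzakhani \cite{M2}, and (iv) to Anantharaman and Monk \cite{AM1}. See \cite{HMT,HSW} for refinements of (iv). Our proof uses the moment computation of \cite{MP}. Part (iv), and only that part, uses the trace estimate (\ref{AM}) through which the main theorem of \cite{AM1} is proved.

\item On a fixed variety, \emph{random} hypersurfaces of large degree equidistribute \cite{SZ}. Here the hypersurface is arbitrary and the genus is the large parameter. The closest result we know about all divisors in large genus is the theorem of Bakker and Grushevsky \cite{BG} that their least slope has order $(\log g)^{-2}$. It concerns the class of a divisor rather than the distribution of its volume.

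\item Theorem \ref{dom} alone does not give Theorem \ref{main}, since the relevant exceptional events have $\PP_g$-probability as large as $1/g$. It excludes only subsurfaces of large area with short boundary. Smaller subsurfaces are removed by a descending induction, and single short geodesics are treated by a separate identity, (\ref{key}).

\item Some restriction on the codimension is necessary. Hyperelliptic curves have codimension $g-2$ and satisfy $\lambda_1\le4/(g-1)$, by the Yang--Yau inequality. We do not know whether Theorem \ref{main} holds in codimension two, and we obtain no rate of convergence.
\end{itemize}

\section{Relations between length functions and volumes}

\noindent
{\bf Notation.} Throughout, $g$ is large. Constants $c,C$ are independent of $g$, of the surface, and of the potential. Tangent vectors to the Teichm\"uller space $\T$ are harmonic Beltrami differentials $\mu$, and we normalize $\omega$ by $\|\mu\|^2=\int_X|\mu|^2dA$. We identify real $(1,1)$-forms with Hermitian operators, so that $\omega$ is the identity $I$ and
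$$\langle (dd^cF)\mu,\mu\rangle=\Hess F(\mu,\mu)+\Hess F(i\mu,i\mu),\qquad \tr dd^cF=\Delta F.$$
Define $\{A_1,\dots,A_m\}$ by
$$A_1\wedge\dots\wedge A_m\wedge\frac{\omega^{N-m}}{(N-m)!}=\{A_1,\dots,A_m\}\,\frac{\omega^N}{N!}.$$
Then
\begin{equation}\label{cyc}
\{A_1,\dots,A_m\}=\sum_{\pi\in S_m}{\rm sgn}(\pi)\prod_{\text{cycles }(i_1\dots i_j)\text{ of }\pi}\tr(A_{i_1}\cdots A_{i_j}),
\end{equation}
which is at most $m!\prod\|A_i\|_1$ in absolute value; $\|\cdot\|_1$ is the trace norm. A \emph{density} is an operator $b\ge0$ with $\tr b=1$. For a density, $\{A,b\}=\tr A(I-b)$ is monotone in $A$.

The annular cover of a simple closed geodesic $\gamma$ of length $\ell=\ell_\gamma$ is
$$\{\zeta=s+i\theta:\ |\theta|<\pi/2\}/\ell\mathbb{Z},\qquad\text{with metric } |d\zeta|/\cos\theta .$$
Let $r=\ell/\cos\theta$ be the length of the circle at height $\theta$. The lift of $\mu$ has a Fourier expansion
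$$\mu=\sum_{n\in\mathbb{Z}}\langle\mu,e_n\rangle\,\mu_n,\qquad \mu_n={\rm const}\cdot\cos^2\theta\;\overline{e^{i\xi_n\zeta}},\qquad \xi_n=\frac{2\pi n}{\ell},$$
where $\mu_n$ has norm one on the cover. This defines tangent vectors $e_n=e_{\gamma,n}$. Put $P_n=\langle\cdot,e_n\rangle e_n$ and
$$x=x_\gamma=\frac{\pi\ell^2}{4},\qquad \psi=\psi_\gamma=\sum_{n\ne0}\frac{P_n}{x+\pi^3n^2},\qquad p_j(x)=\sum_{n\neq0}\frac1{(x+\pi^3n^2)^{j}}.$$
The product formula for $\sinh$ gives
\begin{equation}\label{pV}
p_1=\frac{V'}{V},\qquad p_1'=-p_2,\qquad\text{where } V(x)=\Big(\frac{\sinh(\ell/2)}{\ell/2}\Big)^2 .
\end{equation}

A \emph{$k$-piece} of $X$ is a compact subsurface of area $2\pi k$ with geodesic boundary, possibly disconnected. Let $s_k(X)$ be the least boundary length of a $k$-piece. An \emph{$L$-pants} is an embedded open geodesic pair of pants whose three boundary lengths are at most $L$; two of its boundary curves may coincide in $X$. Let $\tau_L(X)$ be the number of $L$-pants.

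\medskip\noindent
{\bf Three formulas.}

\medskip\noindent
({\bf I}) Let $\phi$ be a smooth potential that is constant outside a compact set. Write $\omega+dd^c\phi=(N+\Delta\phi)\,b$ with $b$ a density. For any locally finite, mapping class group invariant sum over $m$-tuples of closed $(1,1)$-forms on $\T$,
$$\int\sum\{\eta_1,\dots,\eta_m,b\}\,d\nu_\phi=\Big(1-\frac mN\Big)\int\sum\{\eta_1,\dots,\eta_m\}\,d\PP_g,$$
provided the right side converges absolutely. Indeed, by Stokes' theorem the integral of $\sum\eta_1\wedge\dots\wedge\eta_m\wedge dd^c\phi\wedge\omega^{N-m-1}$ vanishes.

\medskip\noindent
({\bf II}) For a simple closed geodesic $\gamma$ we have $dd^c(-1/\ell)=\psi$. More generally, for a smooth function $q$,
$$\eta_\gamma(q):=d\big(q(x)\,d^c(-1/\ell)\big)=q'(x)P_0+q(x)\psi .$$
This follows by the chain rule from
\begin{equation}\label{hess}
d\ell\wedge d^c\ell=\frac{2\ell}{\pi}P_0,\qquad dd^c\ell=\frac4\pi\sum_{n\in\mathbb{Z}}\frac{P_n}{1+\xi_n^2}.
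\end{equation}

\medskip\noindent
({\bf III}) Fix $k$. For a symmetric function $f\ge0$ of the boundary lengths $y=(y_1,\dots,y_n)$, with $|y|=\sum y_i$,
$$\int\sum_{k\text{-pieces }\Sigma}f(\partial\Sigma)\,d\PP_g\le\frac{C_k}{g^k}\sum_{n\le3k}\int_{\mathbb{R}_+^n}f(y)\,e^{|y|}\,y_1\cdots y_n\,dy .$$
In particular, $\PP_g(s_k\le L)\le C_k\,e^{2L}g^{-k}$.

\medskip\noindent
{\bf Basic properties of the vectors $e_n$.}
The measure $|\mu_n|^2dA$ is proportional to $\cos^2\theta\,e^{-2\xi_n\theta}ds\,d\theta$. Direct integration gives
\begin{equation}\label{tails}
\int_{r\ge\Lambda}|\mu_n|^2\le C\Big(\frac{\ell+|n|}{\Lambda}\Big)^3,\qquad
\int_{\theta\ge-1}|\mu_n|^2\le C(1+\xi_n)^3e^{-\xi_n}\quad(n>0).
\end{equation}

\begin{lemm}\label{unif}
If $\ell_\gamma\le L$, then $\sum_n(1+|n|)^{-3/2}\|e_n\|^2\le C_L$. Consequently $\|\eta_\gamma(q)\|_1\le C_L(|q|+|q'|)(x_\gamma)$, and $|\nabla\ell_\gamma|+|\Delta\ell_\gamma|\le C_L$.
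\end{lemm}

\noindent
{\bf Proof.}
Let $w=\min(1,r^{-3/2})$ on the annular cover, and let $W$ be its sum over the fibers of the projection to $X$. Then $\int_XW\le C$ and $|\nabla\log W|\le3/2$. By (\ref{tails}), $\int w|\mu_n|^2\ge c_L(1+|n|)^{-3/2}$. Put $B=\sum|v_i|^2$ for an orthonormal basis $v_i$ of the tangent space. Parseval's identity on the circles shows that the sum in the lemma is at most $C_L\int_XWB$.

Choose $\delta<1/4$ with $\sinh\delta\,\sinh(L+1)<1$. Around each primitive geodesic $\alpha$ shorter than $\delta$ take the tube $T_\alpha=\{r_\alpha\le2\delta\}$. Outside these tubes the injectivity radius is at least $c_L$, so $B\le C_L$ there. For the same reason, $\sum_\alpha\max_{\partial T_\alpha}W\le C_L\int_XW$.

Expand the $v_i$ in Fourier modes on $T_\alpha$. The zero modes contribute at most $1$ to $\int_{T_\alpha}B$, by Bessel's inequality. The modulus of every other mode is monotone in $\theta$ on $T_\alpha$. These modes therefore contribute at most $C\max_{\partial T_\alpha}B$, and $\int_{T_\alpha}B\le C_L$.

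Two noncommuting loops at one point, of lengths $a$ and $a'$, satisfy $\sinh\frac a2\sinh\frac{a'}2\ge1$. Hence $r>2L+1$ at every point lying over $T_\alpha$, except on the central copy of $T_\gamma$ when $\alpha=\gamma$. In the region $r>2L+1$ the function $w$ is subharmonic, because
$$\Delta_X\cos^{t}\theta=t\cos^t\theta\,(t-1-t\cos^2\theta).$$
Thus $\max_{T_\alpha}W\le\max_{\partial T_\alpha}W+{\bf 1}_{\alpha=\gamma}$. Summing over $\alpha$ gives $\int_XWB\le C_L$.
\hfill$\Box$

\begin{lemm}\label{collar}
\begin{enumerate}[(i)]
\item If $\ell$ is the total length of a simple multicurve, then $dd^c(-1/\ell)\ge0$. Moreover, there is an absolute constant $\Lambda_0$ with the following property. Suppose that the multicurve has at most $3k$ components $\gamma$, and that they have embedded, pairwise disjoint one-sided collars $\{r<\Lambda_0(1+\ell_\gamma)\}$. Then $|\nabla\ell|^2\le C\ell$, and for every Lipschitz function $h\ge0$ and every density $b$,
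\begin{equation}\label{gain}
\big\{d\big(h\,d^c(-1/\ell)\big),\,b\big\}\ \ge\ \frac{c_k\,h}{1+\ell}-\frac{C\,|\nabla h|}{\ell^{3/2}}\qquad\text{a.e.}
\end{equation}
\item Given $L$ and $\e>0$, the following holds for all large $\Lambda$. If $\ell_\gamma\le L$ and the collar $\{r\le\Lambda\}$ is embedded, then there are orthonormal $L^2$ Beltrami differentials $e_n^\circ$, $n\in\mathbb{Z}$, supported in it, such that the operators $P_0^\circ,\psi^\circ$ formed from them satisfy
$$\|P_0-P_0^\circ\|_1+\|\psi-\psi^\circ\|_1\le\e .$$
\end{enumerate}
\end{lemm}

In (ii), and below, operators on the tangent space are extended by zero to the space of all $L^2$ Beltrami differentials.

\medskip\noindent
{\bf Proof.}
Let $U$ be a rotation invariant annulus in the cover that embeds in $X$. Let $\chi$ be the minimum of $1$ and the distance to the complement of $U$. Suppose that $\int_{\chi\ne1}|\mu_n|^2\le\delta^2\le1/4$ for all $n$ in a finite set $J$. The differentials $e_n^\circ=\chi\mu_n/\|\chi\mu_n\|$ on $X$ are orthonormal, and we claim that
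\begin{equation}\label{gram}
\Big\|\sum_{n\in J}c_n(e_n-e_n^\circ)\Big\|^2\le C\delta^2\sum_{n\in J}|c_n|^2 .
\end{equation}
Indeed, the harmonic projection of $\chi\mu_n$ is $a_ne_n$, where $a_n=\int\chi|\mu_n|^2$. Both $a_n$ and $\|\chi\mu_n\|$ are $1+O(\delta^2)$. By H\"ormander's inequality, any quadratic differential $u$ on $X$ lies within $C\|\bar\partial u\|$ of the holomorphic ones, with $C$ absolute. Hence $\sum c_n\chi\mu_n/a_n$ differs from its projection by at most $C\|\,|\nabla\chi|\sum c_n\mu_n/a_n\|$. The modes are orthogonal on every circle, and (\ref{gram}) follows.

For (ii), Lemma \ref{unif} shows that the terms with $|n|>n_0$ contribute at most $C_Ln_0^{-1/2}$ to $\|\psi\|_1$. Fix $n_0$ large, apply (\ref{tails}) and (\ref{gram}) to $|n|\le n_0$, and choose the remaining $e_n^\circ$ to complete an orthonormal family in the collar.

For (i), the Cauchy--Schwarz inequality gives $d\ell\wedge d^c\ell\le\ell\sum\ell_\gamma^{-1}d\ell_\gamma\wedge d^c\ell_\gamma$. Hence
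\begin{equation}\label{multi}
dd^c(-1/\ell)\ \ge\ \ell^{-2}\sum_\gamma\ell_\gamma^2\,\psi_\gamma\ \ge\ 0.
\end{equation}
The one-sided collar $U_\gamma$ carries at least a quarter of the mass of $\mu_0$. So $|d\ell_\gamma(\mu)|^2\le C\ell_\gamma\int_{U_\gamma}|\mu|^2$, and disjointness gives $|\nabla\ell|^2\le C\ell$.

Let $\gamma$ be the longest component, with its collar on the side $\theta<0$. Let $J$ be the set of integers between $n_0(1+\ell_\gamma)$ and $2n_0(1+\ell_\gamma)$. Choose first $n_0$ and then $\Lambda_0$ large. By (\ref{tails}) and (\ref{gram}), the operator $Q=\sum_{n\in J}P_n$ has norm at most $2$ and trace at least $|J|/2$. So $\{Q,b\}\ge|J|/4$. Since $\psi_\gamma\ge c(1+\ell_\gamma)^{-2}Q$, (\ref{multi}) gives $\{dd^c(-1/\ell),b\}\ge c_k/(1+\ell)$. Finally, the $(1,1)$-part of $\ell^{-2}dh\wedge d^c\ell$ has trace norm at most $C|\nabla h|\,\ell^{-3/2}$.
\hfill$\Box$

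\begin{lemm}\label{top}
\begin{enumerate}[(i)]
\item A $k$-piece $\Sigma$ with $\ell(\partial\Sigma)\le L$ decomposes into $k$ pants with boundary lengths at most $C_k(1+L)$.
\item There is $A_k$ such that, if in addition $s_{k+1}(X)>A_k(1+L)$, then $\Sigma$ is the only such $k$-piece and $\partial\Sigma$ satisfies the collar hypothesis of Lemma \ref{collar}(i).
\item Always $\tau_L\le C_L\,g$. If $s_k>3kL$, then $\tau_L\le C_L\,k$.
\item Let $\Lambda\ge2L$. With at most $3\tau_{2\Lambda}$ exceptions, the simple closed geodesics of length at most $L$ have embedded, pairwise disjoint collars $\{r\le\Lambda\}$.
\end{enumerate}
\end{lemm}

\noindent
{\bf Proof.}
Part (i) is Bers' theorem for bordered surfaces; see \cite[Chapter 5]{Bu}. For the other parts we use two standard constructions. A simple geodesic arc with ends on a multicurve, and interior disjoint from it, determines a pair of pants together with the components that it joins. Also, if collars of a multicurve are widened until they first touch, the resulting orthogeodesic determines a pair of pants. Its boundary curves are homotopic to concatenations of arcs of the touching circles. So it is a $2\Lambda$-pants if these circles have length at most $\Lambda$.

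For (ii), take $A_k$ so large that the hypothesis excludes every pair of pants outside $\Sigma$ with the length bounds obtained below. If the outer collars of $\partial\Sigma$ touch, the second construction gives such a pair, with lengths $O(1+L)$. If $\Sigma'\ne\Sigma$ is another $k$-piece with $\ell(\partial\Sigma')\le L$, some pair of pants $P$ of its decomposition (i) is not contained in $\Sigma$. Either $P$ lies outside $\Sigma$, or $\partial P$ crosses $\partial\Sigma$ and the first construction applies to an arc of $\partial P$ outside $\Sigma$. In both cases the lengths are $O_k(1+L)$.

For (iii), take a maximal disjoint family of $L$-pants. It has at most $2g-2$ members, and fewer than $k$ if $s_k>3kL$. Any other $L$-pants is crossed by a boundary curve $\alpha$ of the family. It is determined by an arc of $\alpha$ and the one or two geodesics on which this arc ends. By the collar lemma, geodesics of length at most $L$ cross only where the injectivity radius is at least $c_L$. So there are at most $C_L$ choices for each $\alpha$.

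For (iv), suppose that the collar of $\gamma$ is not embedded or meets another collar. One of the two constructions shows that $\gamma$ is a boundary curve of a $2\Lambda$-pants.
\hfill$\Box$

\bigskip\noindent
{\bf References.}
\begin{itemize}
\item Formula (\ref{hess}) and the plurisubharmonicity of $-1/\ell$ are due to Wolpert \cite[Section 3]{W3}. Here is a derivation in our normalization. The first variation is $d\ell(\mu)={\rm Re}\int_\gamma\mu\,ds$, which gives the first half of (\ref{hess}). Wolf's formula for the Hessian \cite{Wf}, summed over $\mu$ and $i\mu$, reads
$$\langle (dd^c\ell)\mu,\mu\rangle=4\int_\gamma(2-\Delta_X)^{-1}|\mu|^2\,ds+\int_\gamma\bar\mu\,(1-\partial_s^2)^{-1}\mu\,ds .$$
The first term equals $\frac4\pi\int\big(1-(\frac\pi2-|\theta|)\tan|\theta|\big)|\mu|^2dA$ over the cover. So both terms are diagonal in the modes. For $\mu=\cos^2\theta\,\overline{e^{i\xi\zeta}}$ the squared norm on the cover is $a=\frac{\ell\sinh\pi\xi}{2\xi(1+\xi^2)}$, and the two terms are $\frac{4a/\pi-\ell}{1+\xi^2}$ and $\frac{\ell}{1+\xi^2}$.

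\item Formula ({\bf III}) follows from Mirzakhani's integration formula \cite{M1}, the inequality $V_{h,n}(y)\le e^{|y|/2}V_{h,n}$ \cite{M2}, and the estimates
\begin{equation}\label{vol}
V_{h,n}\le C\,U_{2h-2+n},\qquad V_{g,0}\ge c\,U_{2g-2},\qquad U_m=\frac{(m-1)!\,(4\pi^2)^m}{\sqrt m}.
\end{equation}
These are given by \cite[Theorem 1.2]{MZ} together with $V_{h-1,n+4}\le V_{h,n+2}$. The complement of a $k$-piece has at most $3k$ components, and the sum of $\prod U_{m_i}$ over its topological types is $O_k(U_{2g-2-k})$.

\item Mirzakhani and Petri \cite[Section 4]{MP} prove Theorem \ref{main}(i) for $\PP_g$ by showing that all joint factorial moments converge to those of the Poisson variables. They show that this also holds when only simple geodesics are counted.
\end{itemize}

\section{Polynomial bounds for potentials}

The aim of this section is to show that a potential is bounded by a power of $g$ outside a very small set.

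\begin{prop}\label{green}
There is an absolute constant $C_0$ such that every potential $\phi$ satisfies
$$\int_{\sys\ge1/g}\phi^4\,d\PP_g\le g^{C_0},\qquad \nu_\phi(E)\le g^{C_0}\,\PP_g(E^+)\quad\text{for } E\subset\{\sys\ge1/g\}.$$
\end{prop}

Let $d_T$ be the Teichm\"uller distance. We use three known facts, in which all constants are absolute.
\begin{enumerate}[(a)]
\item For small $\e$, the $d_T$-diameter of $\{\sys\ge\e\}\subset\M$ is at most $C\log(g/\e)$ (Rafi--Tao \cite{RT}).
\item For every $X\in\T$, the harmonic differentials with $\|\mu\|_\infty<1$ form a holomorphic chart $\mu\mapsto X_\mu$ (Ahlfors--Weill). For $t\le1/2$, the ball $\|\mu\|_\infty\le t$ contains the $d_T$-ball of radius $t/3$ about $X$ and lies in that of radius $2t$.
\item Let $\Theta(Z,W)$ be the difference between the quasi-Fuchsian projective structures on $Z$ determined by $W$ and by $\overline X$. It is holomorphic in $(Z,W)$, and has $L^1$-norm at most $Cg$ by Nehari's bound. Up to a constant factor, $\omega$ is the differential of the $1$-form $\Theta(Z,\overline Z)$ (McMullen \cite[Theorem 7.1]{Mc}, after Takhtajan and Zograf).
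\end{enumerate}
By (c) and Cauchy's estimates, the metric $h_\mu$ in the chart (b) extends holomorphically in $(\mu,\bar\mu)$, with $|h_\mu(v,v)|\le Cg\|v\|_\infty^2$ on the product of the balls of radius $3/4$. Radial integration in both variables, and one more Cauchy estimate, give a function $\Phi$ on $\|\mu\|_\infty\le1/2$ with
\begin{equation}\label{chart}
dd^c\Phi=\omega,\qquad -Cg\le\Phi\le0,\qquad \big|h_\mu(v,v)-\|v\|^2\big|\le Cg\,\|\mu\|_\infty\|v\|_\infty^2 .
\end{equation}
Thus $u=\phi+\Phi$ is plurisubharmonic and nonpositive in the chart.

\medskip\noindent
{\bf Proof of Proposition \ref{green}.}

\medskip\noindent
{\bf Claim 1.} {\em There is a surface $X_1$ with $\sys X_1\ge c/g$ and $\phi(X_1)\ge-Cg$.}

\medskip
We use a plumbing family; a similar one appears in \cite[Section 3]{BG}. Let $\phi(X_0)=0$, and let $\gamma_1,\dots,\gamma_k$ be the primitive geodesics of $X_0$ shorter than $1/2$, so that $k\le N$. Their collars $\{r\le2\}$ are embedded and disjoint. Write the $j$th collar conformally as $\{0\le{\rm Im}\,w\le m_j\}/\mathbb{Z}$. Change its complex structure by the real linear map $1\mapsto1$, $im_j\mapsto z_j$. This defines a holomorphic map $F:\mathbb{H}^k\to\T$ with $F(im_1,\dots,im_k)=X_0$. Integer translations of $z$ correspond to Dehn twists.

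In $F(z)$ the $j$th cylinder has modulus $y_j={\rm Im}\,z_j$. The vector $\partial/\partial z_j$ is represented by a Beltrami differential of size $3/(2y_j)$ on the middle third of that cylinder. By the Schwarz lemma this middle third has hyperbolic area at most $C/y_j$. The supports are disjoint, so
$$F^*\omega\le C\sum y_j^{-3}\,i\,dz_j\wedge d\bar z_j=C\,dd^c\sum y_j^{-1}.$$

Let $a_j\ge1$ be the total modulus of the two annuli $\{1\le r\le2\}$ in the $j$th collar. On $\{y_j\ge a_j\}$ the function $\phi\circ F+C\sum1/y_j$ is plurisubharmonic, periodic and bounded above. It therefore extends to the polydisc with coordinates $e^{2\pi iz_j}$. The maximum principle gives $X_1=F(z)$ with all $y_j=a_j$ and $\phi(X_1)\ge-Ck$.

Conformally, $X_1$ is obtained from $X_0$ by deleting the sets $\{r<1\}$ and gluing the resulting circles by isometries. In this piecewise hyperbolic metric the area is at most $4\pi g$, and all essential curves have length at least $c$. So all extremal lengths on $X_1$ are at least $c/g$, and the collar lemma gives $\sys X_1\ge c/g$.

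\medskip\noindent
{\bf Claim 2.} {\em If $\sys X\ge1/(2g)$, there is $Y$ with $d_T(X,Y)\le g^{-11}$ and $\phi(Y)\ge-g^C$.}

\medskip
We chain the three circles inequality, as in the doubling estimates of \cite{DF}. In the chart at any point $Z$, let $M(t)$ be the maximum of $u$ on $\|\mu\|_\infty\le t$. It is a nonpositive convex function of $\log t$. Hence
\begin{equation}\label{three}
M(t)\ge\log_2\Big(\frac1{2t}\Big)\,M(1/4)\qquad(0<t\le1/4).
\end{equation}
Let $m(Z)$ be the minimum of $-\phi$ on the $d_T$-ball of radius $1/24$ about $Z$. By (b), (\ref{chart}) and (\ref{three}), $m(Z)\le C(m(Z')+g)$ whenever $d_T(Z,Z')\le1/24$. By (a), $O(\log g)$ such steps lead from $X_1$ to $X$. So $m(X)\le g^C$. One more use of (\ref{three}), with $t=g^{-11}/2$, proves the claim.

\medskip
Now let $\sys X\ge1/(2g)$. The mean value inequality gives $\|v\|_\infty\le Cg\|v\|$ for tangent vectors at $X$. By (\ref{chart}), on the ball $\|\mu\|\le g^{-7}$ the Weil--Petersson metric is $1+O(g^{-3})$ times the Euclidean one. Put $\rho=g^{-8}$. The Weil--Petersson ball $B(X,\rho)\subset\T$ then has volume $(1+o(1))\,v_0$, where $v_0$ is the volume of a Euclidean ball of radius $\rho$. It is contained in the Euclidean ball $B'$ of radius $\rho'=(1+1/g)\rho$ centered at the point $Y$ of Claim 2. The volume of $B'$ is at most $e^6v_0$.

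Restrict $u$ to the disc of radius $2\rho'$ in a complex line through $Y$. By the Riesz representation, its normalized $L^4$-norm on each concentric circle of radius at most $\rho'$ is at most $C|u(Y)|$. Averaging over lines and radii gives
\begin{equation}\label{loc1}
\int_{B(X,\rho)}\phi^4\le g^Cv_0 .
\end{equation}
The spherical means of $u$ about $Y$ are convex in the logarithm of the radius, and lie between $u(Y)$ and $0$. By Green's formula, the Euclidean Laplacian of $u$ has mass at most $CN\rho^{-2}|u(Y)|\,v_0$ on $B'$. Since $dd^cu\ge0$ and the two metrics are comparable,
\begin{equation}\label{loc2}
\int_{B(X,\rho)}(N+\Delta\phi)\le g^Cv_0 .
\end{equation}

For $E\subset\{\sys\ge1/g\}$, integrate (\ref{loc1}) and (\ref{loc2}) over all $X$ within distance $\rho$ of $E$, and apply Fubini's theorem to pairs of points modulo the mapping class group. Along a path $X_t$ the hyperbolic metrics are $\exp\int\|\dot X_t\|_\infty dt$-bi-Lipschitz. So these $X$ belong to $E^+$, and both estimates follow.
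\hfill$\Box$

\medskip
Fix $A=C_0+4$. Call a potential \emph{tame} if it is smooth, constant outside a compact set, and bounded below by $-g^A$.

\begin{lemm}\label{trunc}
If $\phi$ is a proper potential, then $\nu_\phi(\M)\le1$, and there is a tame potential $\tilde\phi$ such that
$$\Big|\int\chi\,d\nu_\phi-\int\chi\,d\nu_{\tilde\phi}\Big|\le g^{-2}\|\nabla\chi\|_\infty$$
for all Lipschitz functions $\chi$ supported in $\{\sys\ge1/g\}$.
\end{lemm}

\noindent
{\bf Proof.}
Let $\phi_M=F(\phi)$, where $F$ is smooth and convex, equals $t$ for $t\ge-M$, and is constant for $t\le-M-1$. This is a smooth potential, constant outside a compact set, so $\nu_{\phi_M}$ is a probability measure. Letting $M\to\infty$ gives $\nu_\phi(\M)\le1$. Also
$$\int\frac{|\nabla\phi_M|^2}{(1-\phi_M)^2}\,d\PP_g=-\int\frac{\Delta\phi_M}{1-\phi_M}\,d\PP_g\le N,$$
and the same bound holds for $\phi$ in the limit.

Take $\tilde\phi=\phi_M$ with $M=g^{A-1}$. Integrate by parts, then use the Cauchy--Schwarz inequality and Proposition \ref{green}. The difference in the lemma is at most
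$$\frac{\|\nabla\chi\|_\infty}{N}\int_{\sys\ge1/g,\ \phi\le-M}|\nabla\phi|\,d\PP_g\le\frac{\|\nabla\chi\|_\infty}{\sqrt N}\cdot\frac{2g^{C_0/2}}{M}.\eqno\Box$$

\section{Asymptotics when the length is fixed}

In this section $\phi=\phi_g$ is a sequence of tame potentials, $\nu=\nu_\phi$, and $b$ is the density in ({\bf I}). Everything we prove applies in particular to $\phi=0$, that is, to $\PP_g$.

\begin{theo}\label{fixed}
\begin{enumerate}[(i)]
\item For all fixed $k,p\ge1$ and $L$, we have $\nu(s_k\le L)\to0$ and $\int\tau_L^p\,d\nu\to0$.
\item Statement (i) of Theorem \ref{main} holds for $\nu$.
\end{enumerate}
\end{theo}

\noindent
{\bf Proof of (i).}

\medskip\noindent
{\bf 1.} {\em Pieces of large area.}
Let $\chi=\sum f(\ell(\partial\Sigma))$, summed over $k$-pieces, where $f$ is a smooth cutoff equal to $1$ on $[0,L]$ and to $0$ beyond $L+1$. By Lemma \ref{unif}, each term has bounded Laplacian. Let $\phi_\infty$ be the value of $\phi$ near infinity. By ({\bf III}),
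\begin{equation}\label{deep}
\nu(s_k\le L)\le\int\chi\,d\PP_g+\frac1N\int(\phi-\phi_\infty)\,\Delta\chi\,d\PP_g=O_{k,L}(g^{A-k}).
\end{equation}
Taking $k>A+p$ in Lemma \ref{top}(iii), we see that $\int\tau_L^p\,d\nu$ is bounded for all fixed $p$ and $L$.

\medskip\noindent
{\bf 2.} {\em Descent in the area.}
By (\ref{deep}), the first assertion of (i) holds for $k>A$. Assume that it holds for $k+1$ and all lengths. Fix $L_0$ and $L\ge2L_0+2$. Let $h\ge0$ be a smooth function equal to $1$ on $[0,L/2]$ and to $0$ beyond $L$, with $|h'|\le3/L$. Put
$$\eta=\sum_{k\text{-pieces }\Sigma}d\big(h(\ell)\,d^c(-1/\ell)\big),\qquad \ell=\ell(\partial\Sigma).$$

By Lemma \ref{unif}, the trace of a term is $O(1)$ if $\partial\Sigma$ is connected, and $O(\ell^{-2})$ in general. The function $|y|^{-2}$ is locally integrable against $y_1\cdots y_n\,dy$ when $n\ge2$. So ({\bf I}) and ({\bf III}) give
$$\int\{\eta,b\}\,d\nu=O(g^{-k}).$$
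On the event $s_{k+1}>A_k(1+L)$, Lemma \ref{top}(ii) and (\ref{gain}) give
$$\{\eta,b\}\ge\frac{c_k}{1+L_0}\,{\bf 1}_{s_k\le L_0}-\frac{C}{L^2},$$
with $C$ absolute. On the complementary event we use only $dd^c(-1/\ell)\ge0$ and Lemmas \ref{unif} and \ref{top}(i). They give $\{\eta,b\}\ge-C_{k,L}\,\tau_{L'}^k$ for some $L'=L'(k,L)$. This event has probability $o(1)$ and $\tau_{L'}$ has bounded moments, so its contribution is at least $-o(1)$. Therefore
$$\limsup_{g\to\infty}\nu(s_k\le L_0)\le C_k(1+L_0)/L^2 .$$
Letting $L\to\infty$ completes the induction.

The case $k=1$ shows that $\nu(\tau_L>0)\to0$. Since the moments of $\tau_L$ are bounded, they tend to zero.
\hfill$\Box$

\medskip\noindent
{\bf Proof of (ii).}
A non-simple primitive closed geodesic of bounded length fills a subsurface of bounded area and boundary length. By (i), we may therefore count only simple geodesics, and all sums over $\gamma$ below run over these. Let $n_L$ be the number of those of length at most $L$.

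Fix $L$ and $\e>0$. By Lemmas \ref{collar}(ii) and \ref{top}(iv), there is $\Lambda$ with the following property. On every surface one can choose an orthonormal family $e^\circ_{\gamma,n}$, indexed by $n\in\mathbb{Z}$ and the curves with $\ell_\gamma\le L$, such that the corresponding operators satisfy
\begin{equation}\label{model}
\|P_{\gamma,0}-P^\circ_{\gamma,0}\|_1+\|\psi_\gamma-\psi_\gamma^\circ\|_1\le\e
\end{equation}
for all but $3\tau$ curves, where $\tau=\tau_{2\Lambda}$. For the exceptional curves we choose the vectors arbitrarily, subject to orthonormality; the left side is then at most $C_L$.

Put $\eta^\circ_\gamma(q)=q'P^\circ_{\gamma,0}+q\psi_\gamma^\circ$. These model operators have orthogonal ranges for distinct $\gamma$, and
$$\tr(\psi_\gamma^\circ)^j=p_j,\qquad \tr\eta_\gamma^\circ(q)=q'+p_1q .$$
They are used only to prove pointwise inequalities. Constants below may depend on $L$ and on the test functions, but not on $\e$.

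\medskip\noindent
{\bf 1.} {\em Moment bounds.}
Let $f_1,\dots,f_m$ be smooth functions of $x\in[0,\infty)$ vanishing for $\ell\ge L$. Put
$$q_i(x)=-\frac1{V(x)}\int_x^\infty Vf_i .$$
By (\ref{pV}), $q_i'+p_1q_i=f_i$. For distinct $\gamma_1,\dots,\gamma_m$, formula (\ref{cyc}) gives
\begin{equation}\label{prod}
\{\eta^\circ_{\gamma_1}(q_1),\dots,\eta^\circ_{\gamma_m}(q_m),b\}
=\prod_if_i(x_{\gamma_i})-\sum_i\tr\big(\eta^\circ_{\gamma_i}(q_i)\,b\big)\prod_{j\ne i}f_j(x_{\gamma_j}).
\end{equation}
Without the entry $b$, only the first product is present.

First let all $f_i$ equal one nonincreasing function $f$ with values in $[0,1]$, and put $S=\sum_\gamma f(x_\gamma)$. Then $|q|+|q'|\le Cf$. By orthogonality, $\sum_\gamma|\tr(\eta_\gamma^\circ(q)b)|\le C$. Summing (\ref{prod}) over distinct tuples and using (\ref{model}), we get
$$\sum\{\eta_{\gamma_1}(q),\dots,\eta_{\gamma_m}(q),b\}\ge(1-C\e)S^m-C(1+\tau)S^{m-1}.$$
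By ({\bf I}), Lemma \ref{unif} and \cite{MP}, the $\nu$-integral of the left side is bounded. Take $\e$ small and apply H\"older's inequality. It follows that $\int S^md\nu$ is bounded. Hence all moments of every $n_L$ are bounded.

\medskip\noindent
{\bf 2.} {\em The density $b$ avoids short geodesics.}
We show that for every $L_0$,
\begin{equation}\label{avoid}
\int y_{L_0}\,d\nu\to0,\qquad\text{where }y_{L_0}=\sum_{\ell_\gamma\le L_0}\tr\big((P_{\gamma,0}+\psi_\gamma)\,b\big).
\end{equation}
Take $R>\pi L_0^2/4$. Let $q\ge0$ be smooth, equal to $1$ on $[0,R]$ and to $0$ beyond $3R$, with $|q'|\le1/R$. Choose $L$ with $\pi L^2/4=3R$. We compare the closed forms $\eta_\gamma(p_1q)$ and $\eta_\gamma(q)\wedge\psi_\gamma$.

By (\ref{pV}), their model traces agree:
\begin{equation}\label{same}
\tr\eta_\gamma^\circ(p_1q)=p_1q'+(p_1^2-p_2)\,q=\{\eta^\circ_\gamma(q),\psi^\circ_\gamma\}.
\end{equation}
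Denote this number by $T$, and put $u_0=\tr(P^\circ_{\gamma,0}b)$ and $u_j=\tr((\psi_\gamma^\circ)^jb)$ for $j=1,2$. Formula (\ref{cyc}) gives
\begin{align*}
\{\eta_\gamma^\circ(p_1q),b\}&=T-(p_1q'-p_2q)u_0-p_1qu_1,\\
\{\eta_\gamma^\circ(q),\psi_\gamma^\circ,b\}&=T-(q'+p_1q)u_1-p_1(q'u_0+qu_1)+2qu_2 .
\end{align*}
Subtracting,
\begin{equation}\label{key}
\{\eta_\gamma^\circ(p_1q),b\}-\{\eta_\gamma^\circ(q),\psi_\gamma^\circ,b\}=q\,(p_2u_0+p_1u_1-2u_2)+q'u_1 .
\end{equation}
Since $u_2\le u_1/(x+\pi^3)$, we have $p_1u_1-2u_2\ge2u_1/(x+4\pi^3)$. By orthogonality, $\sum_\gamma u_1\le1$. So (\ref{model}) and (\ref{key}) give
\begin{equation}\label{keysum}
\sum_\gamma\Big(\{\eta_\gamma(p_1q),b\}-\{\eta_\gamma(q),\psi_\gamma,b\}\Big)\ge c_{L_0}\,y_{L_0}-\frac1R-C(\e\,n_L+\tau).
\end{equation}

Integrate the left side against $\nu$, using ({\bf I}) with $m=1$ and $m=2$. By (\ref{model}) and (\ref{same}), the result is at most
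$$C\int\big((\e+1/N)\,n_L+\tau\big)\,d\PP_g .$$
Now let $g\to\infty$, then $\e\to0$, and then $R\to\infty$. By part (i) and Step 1, (\ref{keysum}) yields (\ref{avoid}).

\medskip\noindent
{\bf 3.} {\em Factorial moments.}
Return to arbitrary $f_1,\dots,f_m$. Apply ({\bf I}) to the sum over distinct tuples, and use (\ref{model}) and (\ref{prod}) on both sides. Letting $g\to\infty$ and then $\e\to0$, we obtain
$$\limsup_{g\to\infty}\Big|\int\sum\prod_if_i(x_{\gamma_i})\,d(\nu-\PP_g)\Big|\le C\limsup_{g\to\infty}\int n_L^{m-1}y_L\,d\nu .$$
Since $y_L\le C_Ln_L$, the right side is zero by Step 1, (\ref{avoid}) and the Cauchy--Schwarz inequality. Approximate indicators of intervals from above and below by smooth functions. The factorial moments of the counts then have the same limits under $\nu$ as under $\PP_g$. These are the Poisson moments \cite{MP}, which determine the law.
\hfill$\Box$

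\section{Asymptotics for variable length}

We now allow lengths of order $\log g$, and then prove the theorems of Section 1. Put $\sigma(t)=\min(1,\max(0,t-1))$. By Theorem \ref{fixed}(ii), tame potentials satisfy
\begin{equation}\label{thin}
\limsup_{g\to\infty}\nu_\phi(\sys\le2\e)=O(\e^2)\qquad(\e\to0).
\end{equation}

\begin{lemm}\label{logs}
There is an absolute constant $c_0>0$ such that $\nu_\phi(s_1\le2c_0\log g)\to0$ for every sequence of tame potentials.
\end{lemm}

\noindent
{\bf Proof.}
Write $\nu=\nu_\phi$ and fix an integer $K>C_0+4$. Proposition \ref{green}, ({\bf III}) and (\ref{thin}) give $\nu(s_K\le\log g)\to0$. It therefore suffices to prove, for $k<K$ and $L=L_g\to\infty$, that
$$\nu(s_{k+1}\le8A_kL)\to0\quad\text{implies}\quad\nu(s_k\le L)\to0 .$$

Fix $\e>0$ and $L_0\ge1$, and put
$$\chi=\sigma\Big(\frac{\sys}{\e}\Big)\,\sigma\Big(\frac{s_k}{L_0}\Big)\,\sigma\Big(\frac{2L}{s_k}\Big)\,\sigma\Big(\frac{s_{k+1}}{4A_kL}\Big).$$
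On $\{\sys\ge\e\}$ we have $\|\mu\|_\infty\le C_\e\|\mu\|$, so the logarithm of every length function has gradient at most $C_\e$. Hence $\chi$ is compactly supported and $|\nabla\chi|\le C_\e$.

On the support of $\chi$, Lemma \ref{top}(ii) applies with $3L$ in place of $L$. So near this support $s_k$ is locally the length of one fixed multicurve, which satisfies the collar hypothesis. The form $\eta=d\big(s_k\chi\,d^c(-1/s_k)\big)$ has a compactly supported Lipschitz primitive. By Stokes' theorem, $\int\{\eta,b\}\,d\nu=0$. On the other hand, (\ref{gain}) with $h=s_k\chi$ gives
$$\{\eta,b\}\ge\frac{c_k}2\,\chi-C_\e L_0^{-1/2}.$$
Consequently
$$\nu(s_k\le L)\le C_{k,\e}L_0^{-1/2}+\nu(\sys\le2\e)+\nu(s_k\le2L_0)+\nu(s_{k+1}\le8A_kL).$$
Let $g\to\infty$, then $L_0\to\infty$, and then $\e\to0$. By Theorem \ref{fixed}(i) and (\ref{thin}), the right side tends to zero.
\hfill$\Box$

\medskip\noindent
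{\bf Proof of Theorem \ref{pot}.}
Let $\phi$ be proper and $\nu=\nu_\phi$. Apply Lemma \ref{trunc} to the functions
$$\sigma(\sys/\e),\qquad \sigma(\sys/\e)\,\sigma\Big(\frac{s_1}{c_0\log g}\Big),\qquad \sigma(\sys/\e)\exp\Big(-\sum_\gamma f(\ell_\gamma)\Big).$$
Here $f\ge0$ is smooth and compactly supported, and the sum runs over all primitive closed geodesics. There are $O(g)$ such geodesics of bounded length, so all three functions have gradient $O_{\e,f}(g)$. Let $g\to\infty$ and then $\e\to0$. By (\ref{thin}), the first function shows that $\nu(\M)\to1$ and that (\ref{thin}) holds for $\nu$. The second gives (ii), by Lemma \ref{logs}. The third gives (i), by Theorem \ref{fixed}.

For (iii) we follow \cite[Section 4.5]{M2}. Let $H(X)$ be the least value of $\ell(\Gamma)/(2\pi m)$ over geodesic multicurves $\Gamma$ that cut $X$ into two connected parts, the smaller of area $2\pi m$. The Cheeger constant is at least $H/(1+H)$ \cite[Proposition 4.7]{M2}. By the integration formula and (\ref{vol}), the $\PP_g$-probability of such a cut with given $m$ and $\ell(\Gamma)\le L$ is at most
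$$C\,\frac{U_mU_{2g-2-m}}{U_{2g-2}}\sum_{n\ge1}\frac{e^LL^{2n}}{n!\,(2n)!}\le C\,e^{L+3L^{2/3}}\binom{2g-2}{m}^{-1}.$$
The binomial coefficient is at least $((2g-2)/m)^m$, and at least $4^m/(2m+1)$. So for $L=am$ with $a<2\log2$, the sum over $m_0\le m\le g-1$ is $O_{a,m_0}(g^{-m_0})$.

Take $m_0>C_0$. By Proposition \ref{green} and (\ref{thin}), for every $a<2\log2$ the $\nu$-probability of a cut with $m\ge m_0$ and $\ell(\Gamma)\le am$ tends to zero. Cuts with $m<m_0$ are excluded by (ii) and Lemma \ref{top}(i). This proves (iii). By Cheeger's inequality, there is also an absolute constant $\delta>0$ with $\nu(\lambda_1\le2\delta)\to0$.

For (iv) we use the following estimate of Anantharaman and Monk. Let ${\rm TF}_\vartheta$ be the set of surfaces with $\sys>\vartheta$ that contain no pair of pants or one-holed torus with all boundary geodesics of length at most $\vartheta\log g$. Write $\lambda_1=1/4+r_1^2$. Fix a smooth even function $G\ge0$ with support $[-1,1]$ and nonnegative Fourier transform, and put $G_L(t)=G(t/L)$. Then for every $\beta>0$ and all sufficiently small $\vartheta>0$ there are $a\ge1/\beta$ and $m\ge1$ such that, with $L=a\log g$,
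\begin{equation}\label{AM}
\int_{{\rm TF}_\vartheta}\lambda_1^m\,\widehat{G_L}(r_1)\,d\PP_g=O(e^{\beta L}).
\end{equation}
This is the bound established in the proof of \cite[Theorem 1.6]{AM1}; see \cite[Section 2]{AM2} for an exposition. If $\lambda_1\le1/4-\e$, then $\widehat{G_L}(r_1)\ge c\,e^{\sqrt\e\,L/2}$. For $\beta<\sqrt\e/2$, Markov's inequality gives
$$\PP_g\big({\rm TF}_\vartheta,\ \delta\le\lambda_1\le1/4-\e\big)=O\big(g^{1-\sqrt\e/(2\beta)}\big).$$

Choose $\beta$ so small that this is $o(g^{-C_0})$, and take $\vartheta<c_0/6$ small. The event just estimated contains $E^+$, where
$$E=\{\sys\ge2\vartheta,\ \ s_1\ge c_0\log g,\ \ 2\delta\le\lambda_1\le1/4-2\e\}.$$
By Proposition \ref{green}, $\nu(E)\to0$. Together with (ii), (iii) and (\ref{thin}), this gives $\limsup\nu(\lambda_1\le1/4-2\e)=O(\vartheta^2)$, and $\vartheta$ is arbitrarily small. Finally, $\lambda_1\le1/4+o(1)$ on all of $\M$ by Huber's theorem. This proves (iv).
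\hfill$\Box$

\medskip\noindent
{\bf Proof of Theorems \ref{main} and \ref{dom}.}
Let $\lambda$ be the Hodge class and $\partial$ the total boundary class of $\Mb$. We use the following facts.
\begin{itemize}
\item The form $\omega$ extends to a closed positive current on $\Mb$ with continuous local potentials. Its class is $c\,\kappa_1$, where $c>0$ and $\kappa_1=12\lambda-\partial$ \cite{W1,W2}.
\item The class $s\lambda-\partial$ is ample for $s>11$ \cite{CH}.
\item The closure of a hypersurface $D\subset\M$ has class $a\lambda-\sum b_i\delta_i$, where the $\delta_i$ are the boundary classes, $a>0$ and $b_i\ge0$. Indeed, a multiple of $D$ is cut out by a section of a power of $\lambda$, by Harer's theorem. This section extends to $\Mb$, because the Satake boundary has codimension two; see \cite{HM}.
\end{itemize}

Let $Z$ be an effective $\mathbb{Q}$-divisor of class $\kappa_1$ whose support contains the boundary. By the $\partial\bar\partial$-lemma, $c[Z]=\omega+dd^c\phi$, where $\phi$ is locally a continuous function plus logarithmic poles along $Z$. After subtracting its maximum, $\phi$ is a proper potential. The measure $\nu_\phi$ is a fixed multiple of $[Z]\wedge\omega^{N-1}$ on $\M$, so it depends linearly on $Z\cap\M$.

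Put $D'=(\overline D+\sum b_i\delta_i)/a$, which is effective of class $\lambda$. Let $Y$ be an effective $\mathbb{Q}$-divisor in the ample class $155\lambda-14\partial$. Then
$$Z_1=\frac1{13}\,(D'+Y+\partial),\qquad Z_0=\frac{1}{155}\,(12Y+13\partial)$$
both have class $\kappa_1$ and contain the boundary. Let $\nu_1$ and $\nu_0$ be the corresponding measures. The contribution of $Y$ cancels in $156\nu_1-155\nu_0$, so this measure is a multiple of $\PP_D$. By Theorem \ref{pot} its mass tends to $1$, along every sequence of hypersurfaces and hence uniformly. Thus
$$\PP_D=(1+o(1))\,(156\,\nu_1-155\,\nu_0).$$
Statements (i)--(iv) hold for both $\nu_1$ and $\nu_0$, so they hold for $\PP_D$. Moreover $\PP_D\le157\,\nu_1$ for large $g$, and Theorem \ref{dom} follows from Proposition \ref{green}.
\hfill$\Box$

\end{document}
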